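\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\dr}{\mathfrak v}
\newcommand{\nn}{\mathfrak n}
\newcommand{\ee}{\mathbf e}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cX}{\mathcal X}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\title[Roll waves under large perturbations]{Stability of roll waves under large perturbations in the KdV limit of inclined thin film flow}
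\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Barker proved that roll waves of the KdV-KS equation with periods between about $8.44$ and $26.06$ are stable in the KdV limit under sufficiently small localized perturbations. We remove the smallness assumption. For each such period there is a point $z_*$ in the finite gap of the Lax operator with the following property. A localized perturbation of any size that does not create an eigenvalue at $z_*$ decays, up to phase modulation, once the equation is close enough to KdV. The limiting basin of attraction thus contains the complement of an explicit hypersurface. The proof shows that on time average the large part of a solution consists of breathers, whose eigenvalues drift away from $z_*$ and into the continuous spectrum.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the basin of attraction of periodic traveling waves, or roll waves, of the Korteweg-de Vries--Kuramoto-Sivashinsky equation (KdV-KS)
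\begin{equation}\label{gks}
u_t+uu_x+u_{xxx}+\delta(u_{xx}+u_{xxxx})=0,\qquad t>0,\ x\in\R,
\end{equation}
for $0<\delta\ll1$. This regime models a film on an incline just above the onset of instability. The normalization used in \cite{B} differs from \eqref{gks} by a rescaling of $t$ and $u$.

All constant solutions of \eqref{gks} are unstable, and strong dispersion is observed to organize the flow into regular trains of pulses \cite{CDK,EMR}. The rigorous stability theory of these trains is local. It applies to perturbations below an unspecified threshold, which depends on $\delta$. It does not say whether a train recovers when a crest is removed or when a large hump is placed on it. We show that in the KdV limit it does recover, unless the disturbance satisfies one explicit scalar condition.

\subsection{Background}

\subsubsection{Diffusive stability}
Diffusive spectral stability of a periodic wave implies that small perturbations in $L^1\cap H^s$ decay in $L^2$ like $t^{-1/4}$, up to a modulation of the phase \cite{BJNRZ1,JNRZ2}. For \eqref{gks} with small $\delta$, Johnson, Noble, Rodrigues and Zumbrun \cite{JNRZ1} reduced spectral stability to the sign of an index found by Bar and Nepomnyashchy \cite{BN}. Barker \cite{B} determined that sign with interval arithmetic.

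\subsubsection{The KdV limit}
We use these results in the form collected in \cite[\S1.1.3]{BJNRZ2}. Brackets $\av\cdot$ denote the spatial mean.

\begin{proposition}[\cite{EMR,BD,JNRZ1,B}]\label{known}
There are $X_l\in[8.43,8.45]$ and $X_r\in[26.0573,26.0575]$ such that the following holds for $X\in(X_l,X_r)$. For small $\delta\ge0$, equation \eqref{gks} has smooth $X$-periodic traveling waves $\bar u_\delta$, whose profiles and speeds have any prescribed finite smoothness in $\delta$. The wave $\bar u_0$ is cnoidal, has elliptic modulus $k>0.9421$, and satisfies $\av{\bar u_0'^2}=\av{\bar u_0''^2}$. The Bloch operators of the linearized KdV equation about $\bar u_0$, with Bloch number $|\xi|\le\pi/X$, have these properties.
\begin{itemize}
\item[(A1)] Nonzero eigenvalues are simple. Zero is an eigenvalue only for $\xi=0$, and has algebraic multiplicity three.
\item[(A2)] The small eigenvalues are $i\alpha_j\xi+O(\xi^2)$, with $\alpha_1,\alpha_2,\alpha_3$ real and distinct.
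\item[(S1)] Each nonzero eigenvalue $\lambda_0$ continues to an eigenvalue $\lambda_0+\delta\lambda_1+O(\delta^2)$ for $\bar u_\delta$, and $\sup_{\xi,\lambda_0}\Re\lambda_1<0$. If $v'$ is the eigenfunction, with $v$ of Bloch type, then
\begin{equation}\label{index}
\Re\lambda_1=-\av{(v''+v'''')\bar v'}/\av{v\bar v'}.
\end{equation}
\end{itemize}
\end{proposition}

By Galilean invariance we assume that $\bar u_0$ has speed zero.

\subsection{Description of the main result}
We measure the distance to the wave near each point, allowing the phase to depend on the point:
\begin{equation}\label{ddef}
|f|_k^2=\sum_{j\le k}\int_\R e^{-\sqrt{|h|}}|f^{(j)}(h)|^2dh,\qquad
d_k[u](x)=\inf_{s\in\R}|u(x+\cdot)-\bar u_\delta(s+\cdot)|_k,\qquad d=d_2.
\end{equation}
The Lax operator of $u$ is $H[u]=\partial_x^2+u/6$ on $L^2(\R)$. The spectrum of $H[\bar u_0]$ has the form
\[
\Sigma=(-\infty,e_3]\cup[e_2,e_1],\qquad e_3<e_2<e_1.
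\]

\begin{theorem}\label{main}
Let $X\in(X_l,X_r)$. There are $z_*\in(e_3,e_2)$ and $c>0$ with the following property. For all $M,\eta>0$ there are $\delta_0,C>0$ such that, if $0<\delta<\delta_0$ and
\begin{equation}\label{hyp}
\|d[u_0]\|_{L^1(\R)}\le M,\qquad \dist\big(z_*,\sigma(H[u_0])\big)\ge\eta,
\end{equation}
then the solution of \eqref{gks} with initial value $u_0$ satisfies
\begin{equation}\label{decay}
\|d[u(t)]\|_{L^2\cap L^\infty}\le C\big(e^{-c\delta t}+\delta^{1/2}(1+\delta t)^{-1/4}\big),\qquad t\ge0.
\end{equation}
For $t\ge C/\delta$ there is a phase $\theta(x,t)$ such that $\|u-\bar u_\delta(\theta)\|_{H^2}+\|\theta_x-1\|_{H^2}$ obeys the same bound.

The spectral condition is necessary. If $\delta_n\to0$, $\|d[u_{0,n}]\|_{L^1}\le M$ and $\dist(z_*,\sigma(H[u_{0,n}]))\to0$, then \eqref{decay} does not hold with $C$ independent of $n$.
\end{theorem}

The point $z_*$ is the only zero in the gaps of the explicit function \eqref{drift}. The size $M$ is arbitrary. The data may have different phases at $\pm\infty$, and may have missing or additional crests.

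\begin{corollary}\label{generic}
Let $X\in(X_l,X_r)$ and $\mathcal Y=\{v:(1+x^2)^{1/2}v\in H^2(\R)\}$. The set of $v\in\mathcal Y$ with $z_*\in\sigma(H[\bar u_0+v])$ is a closed smooth hypersurface. For every $v$ in its complement, which is open and dense, the solution with initial value $\bar u_\delta+v$ satisfies \eqref{decay} for all sufficiently small $\delta>0$.
\end{corollary}

\subsection{Discussion and open problems}
The closest earlier result is the small-data theorem obtained by combining \cite{BJNRZ1,JNRZ1,B}. The recent preprint \cite{V} validates diffusive stability at some fixed parameter values, again with a small-data conclusion. For KdV itself, localized perturbations of periodic waves are studied in \cite{BdR,MT}. Averaging theorems for perturbed KdV equations are available on the circle \cite{KP,H}, and the persistence of a soliton under KdV-KS is studied in \cite{PSU}. Stability under large perturbations is known for KdV-Burgers shocks; see \cite{CEKS}. We know of no earlier theorem of this kind for roll waves. Equation \eqref{gks} has no comparison principle and no known gradient structure, and the waves live on an unstable background.

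Several ingredients adapt known ideas.
\begin{itemize}
\item Breathers on a cnoidal background are described in \cite{KuM,HMP}. Their drift is the analogue of the soliton perturbation theory of \cite{KM}.
\item Higher KdV integrals are used as Lyapunov functionals in \cite{ND}. Our proof of coercivity for large data combines a sum rule in the manner of \cite{DK,KS,DKS} with the variational method of \cite{LM}.
\item The rigidity statement in Lemma \ref{rigid} is related to the theorems of Remling \cite{R} and Kotani \cite{Ko2} on reflectionless limits.
\item The relaxation structure at low frequencies is due to \cite{NR,JNRZ1}, and our compensating functionals are of the type in \cite{SK}.
\end{itemize}

The number $\delta_0$ depends on $M$ and $\eta$ and comes from a compactness argument. We make no claim about perturbations of unlimited size at a fixed $\delta$, nor about the emergence of roll waves from the flat state. We expect that the exceptional hypersurface approximates the stable manifold of an unstable traveling defect, but we do not prove this.

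\subsection{Protocol and reader's guide}
Machine computation enters only through Proposition \ref{known}. The period $X$ is fixed, and all constants may depend on it. We write
\[
\tau=\delta t,\qquad D_k=\int_\R d_k^2\,dx,\qquad D=D_2.
\]

Two elementary facts are used throughout. First, $d_k(x+h)\le e^{\sqrt{|h|}/2}d_k(x)$, so that $\|d_k\|_\infty\le C\|d_k\|_{L^p}$. Second, the distance between two translates of the wave on any unit interval is comparable to the distance between their shifts in $\R/X\mathbb Z$. By chaining overlapping intervals, $D_k$ is therefore comparable to the same quantity computed with the norm of $H^k(-1,1)$ in place of $|\cdot|_k$.

If $D<\infty$, interpolation of the optimal shifts gives $u=\bar u_\delta(\theta_0)+v$ with $\theta_0'-1\in H^\infty$ and $v\in H^2$. In the frame of the wave, $v$ solves a semilinear parabolic equation with forcing in $H^\infty$. The usual $L^2$ estimate gives a unique global solution $v\in C_tH^2\cap L^2_{\rm loc}H^4$, smooth for $t>0$. These are the solutions considered here.

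\subsection{Plan of the paper}
Section \ref{s:breathers} describes the breathers, and Section \ref{s:drift} computes their drift. Section \ref{s:energy} constructs an energy that is coercive for large perturbations. Section \ref{s:average} proves that the eigenvalues of any solution of bounded energy follow the drift. Section \ref{s:damping} gives damping and low-frequency estimates. These are combined in Section \ref{s:proof}.

\section{Cnoidal waves and breathers}\label{s:breathers}

\subsection{Weierstrass form}
Put $P=-u/12$ and $\bar P_\delta=-\bar u_\delta/12$, and define $d_k[P]$ as in \eqref{ddef}. Then $\bar P_0(x)=\wp(x+i\omega')$, where $\wp$ has periods $X$ and $2i\omega'$. Set
\[
Y(z)=4z^3-g_2z-g_3=4\prod_j(z-e_j),\qquad a=P_{xx}-6P^2+\tfrac12g_2,\qquad I=P_x^2-Y(P).
\]
We have $I_x=2P_xa$. The bounded solutions of $a=I=0$ are the translates of $\bar P_0$. In the frame of $\bar P_\delta$, equation \eqref{gks} reads
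\begin{equation}\label{P}
P_t=-a_x+\delta(\hat c_\delta P_x-P_{xx}-P_{xxxx}),
\end{equation}
with $\hat c_\delta$ continuous at $\delta=0$. Let $\mu=\av{\bar P_0}$ and $\beta=-1/12$. Since $\bar P_0'''=12\bar P_0\bar P_0'$, the relation $\av{\bar P_0'^2}=\av{\bar P_0''^2}$ says that
\begin{equation}\label{select}
\int_{e_3}^{e_2}(s-\beta)\sqrt{Y(s)}\,ds=0.
\end{equation}

\subsection{The Lax operator}
For bounded real $P$ we have $H=\partial_x^2-2P$. Let $\psi_\pm$ be the solutions of $\psi''=(2P+z)\psi$ that decay at $\pm\infty$, and let $m_\pm=\psi_\pm'/\psi_\pm$. The diagonal of the kernel of $(z-H)^{-1}$ is $G=1/(m_--m_+)$. It satisfies
\begin{equation}\label{green}
2GG''-G'^2-4(2P+z)G^2=-1.
\end{equation}
We call $P$ \emph{reflectionless} if $m_-(z+i0)=\overline{m_+(z+i0)}$ for almost every $z\in\Sigma$.

If $P$ solves KdV, that is, \eqref{P} with $\delta=0$, the eigenvalue equation is compatible with
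\begin{equation}\label{lax}
\psi_t=4(P-z)\psi_x-2P_x\psi.
\end{equation}
This evolution preserves decay at $\pm\infty$ and the $L^2$ norm of eigenfunctions. The transfer matrix between two points of the $(x,t)$-plane is entire in $z$, real for real $z$, and has determinant one.

The Combes--Thomas bound on the Green function gives
\begin{equation}\label{dich}
|(\psi_+,\psi_+')(x+h)|\le Ce^{-ch}|(\psi_+,\psi_+')(x)|,\qquad h\ge0,
\end{equation}
uniformly when $P$ and $z$ are bounded and $z$ stays away from $\sigma(H)$. If $\psi_1,\psi_2$ are the solutions $\psi_+$ for two potentials $P_1,P_2$, then
\begin{equation}\label{wron}
(\psi_1\psi_2'-\psi_1'\psi_2)(x)=-2\int_x^\infty(P_2-P_1)\psi_1\psi_2.
\end{equation}

Let $\cG=\R\setminus\Sigma$. Given a compact subset of $\cG$ and a $C^1$ bound on $P$, there is $\eps_0>0$ such that, for $z$ in that subset and small $\delta$,
\begin{equation}\label{local}
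\|(H-z)f\|_{L^2}\ge c\|f\|_{L^2}\qquad\text{if $f$ is supported in }\{d_0\le\eps_0\}.
\end{equation}
To see this, use a partition of unity on a large fixed scale and compare with a translate of $\bar P_0$ on each piece.

Let $y(z)$ be the branch of $\sqrt{Y(z)}$ on $\C\setminus\Sigma$ that is positive for $z>e_1$. It is negative on $(e_3,e_2)$. For the cnoidal wave,
\begin{equation}\label{mbar}
m_\pm=\frac{\bar P_0'\pm y}{2(\bar P_0-z)},\qquad \partial_t\log\psi_\pm=\pm2y,\qquad w_0(z):=\av{m_+}\quad(\Im z\ne0).
\end{equation}
For $z\in\cG$ put $\wp_z(x)=\wp(x+i\omega')$ if $z>e_1$, and $\wp_z(x)=\wp(x)$ if $e_3<z<e_2$. Define
\[
S(z)=\av{(\wp_z-z)^{-1}}.
\]
The function $S$ is strictly increasing on each gap, negative on $(e_1,\infty)$ and positive on $(e_3,e_2)$. In particular \emph{$S$ is injective on $\cG$}. The mean of $\wp$ and the Floquet multipliers are the same on all horizontal lines. Hence
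\begin{equation}\label{S}
\Re w_0=\tfrac12yS,\qquad (yS)'=2(\mu-z)/y\qquad\text{on }\cG.
\end{equation}
The second formula is the mean of the identity $y\,\partial_z\frac{y}{\wp-z}+\partial_x\frac{\wp'}{\wp-z}=2(\wp-z)$.

\subsection{Breathers}
\begin{lemma}\label{class}
Let $P\in C^1$ be bounded and reflectionless. If $\sigma(H)=\Sigma$, then $P$ is a translate of $\bar P_0$. Suppose that $\sigma(H)=\Sigma\cup\{z_0\}$ with $z_0\in\cG$. Let $\phi$ be the normalized eigenfunction and $y_0=y(z_0)$. Then $|P|\le C(1+|z_0|)$,
\begin{equation}\label{aI}
a=-4y_0\phi^2,\qquad I=y_0\big(2(\phi^2)''-(16P+8z_0)\phi^2\big),
\end{equation}
and $P^\flat=P-(\log\phi)''$ is a real translate of $\wp_{z_0}$.
\end{lemma}

\begin{proof}
Consider the second case. The Herglotz function $-G(x,\cdot)$ is imaginary on $\Sigma$, and real and monotone in each gap. Its exponential representation gives, as in \cite{C},
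\[
yG=\frac{(z-\nu_1)(z-\nu_2)}{z-z_0}=z-P+\frac{y_0\phi^2}{z-z_0},
\]
where $\nu_1,\nu_2$ lie in the closures of the two bounded gaps of $\sigma(H)$. The second equality uses the residue at $z_0$ and the expansion $2\sqrt z\,G=1-P/z+o(1/z)$. Thus $P=\nu_1+\nu_2-z_0$, which gives the bound. For $F=z-P$ we have
\[
2FF''-F'^2-4(2P+z)F^2+Y(z)=-2(z-P)a-I.
\]
Insert $yG$ in \eqref{green}. The terms of order $z$ and $1$ at infinity give \eqref{aI}. Without an eigenvalue, the same computation gives $a=I=0$.

By \eqref{aI}, $(P,\phi)$ solves an analytic ODE. Put $n=-\phi'/\phi$. The Darboux map $\psi\mapsto\psi'+n\psi$ produces solutions for $P^\flat$. The product of the images of $\psi_\pm$, divided by their Wronskian, is
\[
G^\flat=\big(\tfrac12G''+nG'+(n^2-2P-z)G\big)/(z_0-z).
\]
It has no pole at $z_0$, because both images vanish there and their Wronskian has a double zero. So $yG^\flat$ is a monic linear polynomial in $z$. Equation \eqref{green} for $P^\flat$ then forces $yG^\flat=z-P^\flat$ and $a[P^\flat]=I[P^\flat]=0$. Finally, $P^\flat$ has real poles exactly when $\phi$ has zeros, that is, when $z_0$ is not the top of the spectrum.
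\end{proof}

A \emph{breather} with eigenvalue $z_0$ is a solution of KdV that is of the second type at all times. Formula \eqref{aI} and compactness show that
\begin{equation}\label{size}
\text{$\sup_{x,t}d$ is bounded for bounded $z_0$, and tends to $0$ as $\dist(z_0,\Sigma)\to0$.}
\end{equation}

\section{Drift of a single breather}\label{s:drift}

The KdV and transport terms of \eqref{P} are isospectral. An isolated eigenvalue therefore obeys
\begin{equation}\label{zdot}
\frac{dz}{d\tau}=2\int(P_{xx}+P_{xxxx})\phi^2\,dx.
\end{equation}
In this section we average the right side along a breather and find the sign of the result.

\begin{lemma}\label{formula}
Along a breather with eigenvalue $z$, the right side of \eqref{zdot} is periodic in $t$, with mean
\begin{equation}\label{drift}
\dr(z)=q_0(z)+\frac{q_1(z)}{S(z)},
\end{equation}
where
\[
q_0=-\tfrac{16}3z^3+4z^2-\tfrac{20}3g_2z+\tfrac7{15}g_2-\tfrac8{21}g_3,\qquad
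q_1=-\tfrac{16}7z^2+\big(16\mu+\tfrac{44}{15}\big)z-\tfrac43\mu-\tfrac{16}7g_2.
\]
\end{lemma}

\begin{proof}
The Darboux transform $P^\flat$ solves KdV and has $a[P^\flat]=0$, so it is independent of $t$. The function $1/\phi$ solves its Lax system. Hence
\[
1/\phi=f_+(x)e^{2yt}+f_-(x)e^{-2yt},
\]
where $f_\pm$ are Floquet solutions for $P^\flat$. Their product is a multiple of $P^\flat-z$. Their ratio is positive, since $\phi$ is finite for all $(x,t)$. It follows that a shift of $x$ by $X$ acts on $\phi^2$ as a shift of $t$, and that $\int_\R\phi^2dt$ is a constant multiple of $(P^\flat-z)^{-1}$.

If $P^\flat$ has real poles, we move all $x$-integrals to a line slightly above the real axis. This is allowed because $f_+/f_-$ stays in the right half-plane there, so that $\phi$ remains analytic and exponentially decaying. For any $X$-periodic $q(x)$, unfolding the integral gives
\begin{equation}\label{unfold}
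\text{time mean of }\int q\phi^2dx=\frac1{S(z)}\Big\langle\frac q{P^\flat-z}\Big\rangle.
\end{equation}

Put $V=2P^\flat+z$ and $n=-\phi'/\phi$. Then $n'=V-n^2$, $(\phi^2)''=(6n^2-2V)\phi^2$, and
\[
2P+z=2n^2-V,\qquad 2P''=12n^4-16Vn^2+4V'n+4V^2-V''.
\]
In \eqref{zdot}, move two derivatives onto $\phi^2$. Then eliminate the powers of $n$ with
\[
(j+2)\int qn^{j+1}\phi^2=\int(q'n^j+jqVn^{j-1})\phi^2,
\]
which is the integral of $(qn^j\phi^2)'$. The result is
\[
\int2P''\phi^2=\int\frac{16V^2-7V''}{15}\phi^2,\qquad
\int2P''''\phi^2=\int\frac{-64V^3+92VV''+74V'^2-12V''''}{21}\phi^2.
\]
By the Weierstrass equation, the sum of the two fractions is $q(P^\flat)$, where
\[
q(s)=\frac{16z^2+64sz-20s^2+7g_2}{15}+\frac{336s^2z-384sz^2-64z^3-48g_2s-92g_2z-8g_3}{21}.
\]
We have $q(z)=q_0$. The difference quotient $(q(s)-q(z))/(s-z)$ is affine in $s$ and equals $q_1$ at $s=\mu$. Now apply \eqref{unfold}.
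\end{proof}

\begin{lemma}\label{numbers}
We have $e_2<\frac16$, $g_2>\frac2{15}$ and $\mu>-\frac1{21}$.
\end{lemma}

\begin{proof}
Let $\kappa=1-k^2<0.113$ and $\ell=e_1-e_3$. In terms of the complete elliptic integrals $\mathbf K,\mathbf E$,
\[
e_2=\tfrac13\ell(1-2\kappa),\qquad g_2=\tfrac43\ell^2(1-\kappa+\kappa^2),\qquad \mu=\ell\big(\tfrac13(1+\kappa)-\mathbf E/\mathbf K\big).
\]
Substituting $s=e_2-\ell(1-\kappa)t$ in \eqref{select} gives $1/\ell=12(1-\kappa)\bar t-4(1-2\kappa)$. Here $\bar t$ is the mean of $t\in(0,1)$ for the weight $\sqrt{t(1-t)(\kappa+(1-\kappa)t)}$. This weight is an increasing multiple of $\sqrt{t(1-t)}$ and a decreasing multiple of $t\sqrt{1-t}$. So $\frac12<\bar t<\frac47$, and
\[
2+2\kappa<1/\ell<(20+8\kappa)/7.
\]
This gives $e_2<\frac16$ and $g_2>0.134$.

Next, $\mathbf E-\kappa\mathbf K=k^2\int_0^{\pi/2}\cos^2t\,(1-k^2\sin^2t)^{-1/2}dt\le1-\kappa$, and $\mathbf K\ge\log(4/\sqrt\kappa)>2.47$. Hence
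\[
-\mu\le\ell\Big(\frac{1-\kappa}{2.47}-\frac{1-2\kappa}3\Big)\le\frac{0.072+0.262\kappa}{2+2\kappa}<\frac1{21}.\qedhere
\]
\end{proof}

\begin{proposition}\label{sign}
There is $z_*\in(e_3,e_2)$ such that $\dr<0$ on $(e_3,z_*)$, $\dr>0$ on $(z_*,e_2)$, and $\dr<0$ on $(e_1,\infty)$. Thus every orbit of $\dot z=\dr(z)$ in $\cG\setminus\{z_*\}$ tends to a band edge.
\end{proposition}

\begin{proof}
In this proof take $y=\sqrt Y>0$ on both gaps; the formula for $(yS)'$ is unaffected. Averaging $(\bar P_0^j)''$ for $j=1,2,3$ gives
\[
\av{\bar P_0^2}=\frac{g_2}{12},\quad\av{\bar P_0^3}=\frac{3g_2\mu+2g_3}{20},\quad
\av{\bar P_0'^2}=-\frac{2g_2\mu+3g_3}5,\quad\av{\bar P_0''^2}=\frac{2g_2^2+36g_3\mu}7.
\]
Multiplying out, we find
\[
(\mu-z)q_0+\tfrac14Y'q_1=\big(\tfrac65-\tfrac8{21}z+\tfrac{32}3\mu\big)Y+2\av{\bar P_0''^2-\bar P_0'^2},
\]
and the last term is zero. So $\Delta=yS\dr$, which vanishes at the edges, satisfies by \eqref{S}
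\[
\Delta'=16yf,\qquad f=-pS+\tfrac13(r-z),\qquad p=z^2-\tfrac12z+\tfrac5{12}g_2,\qquad r=1+7\mu.
\]
Lemma \ref{numbers} gives $p>(z-\frac16)(z-\frac13)$ and $r>\frac23$.

\emph{The infinite gap.} Here $(z-\mu)^{-1}\le-S\le(z-e_2)^{-1}$, the first bound being Jensen's inequality. If $z\le\frac16$ or $\frac13\le z\le r$, then clearly $f>0$. If $\frac16<z<\frac13$, then $f>z-\frac13+\frac13(\frac23-z)>0$. If $z>r$, then
\[
f>(z-r)\Big(\frac{z-1/6}{z+1/21}-\frac13\Big)>0.
\]
Thus $\Delta>0$, and $\dr<0$ because $S<0$.

\emph{The edges of the finite gap.} For $z$ inside a band, take $v=\psi_+^2$ in \eqref{index}; then $v'$ is an eigenfunction \cite{BD,B}. Let $V=2\bar P_0+z$ and $\varrho=|\psi_+|^2$, a multiple of $\bar P_0-z$. The quantity $J=\Im(\bar\psi_+\psi_+')$ is constant, and
\[
\Im(\bar vv')=2J\varrho,\qquad\Im(\bar v'v'')=J(2\varrho''-8V\varrho),\qquad v'''=4Vv'+2V'v.
\]
So \eqref{index} equals
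\[
\Gamma(z)=\frac{\av{(2V''-4V-16V^2)\varrho}}{\av\varrho}
=\frac{16z^3+(48\mu+4)z^2+4\mu z-\frac23g_2-8g_2\mu-4g_3}{\mu-z}.
\]
By (S1), $\Gamma(e_j)<0$. By \eqref{S}, $S(e_j)=4(\mu-e_j)/Y'(e_j)$. Using $Y(e_j)=0$, we obtain $\dr(e_j)=0$ and $8f(e_j)=S(e_j)\Gamma(e_j)$. Hence $f<0$ at $e_3$ and at $e_2$. So $\Delta<0$ near $e_3$ and $\Delta>0$ near $e_2$, and $\Delta$ has an odd number of zeros in between, counted with multiplicity.

\emph{The number of zeros.} On $[e_3,e_2]$ we have $p>0$, and both $\Delta$ and $\Delta'$ vanish at the endpoints. If $\Delta$ had three interior zeros, then $(\Delta'/p)'$ would have five, by Rolle's theorem. But
\begin{align*}
\tfrac1{16}yp^2(\Delta'/p)'&=2(z-\mu)p^2+\tfrac16Y'(r-z)p-\tfrac13Y\big(p+(r-z)p'\big)\\
&=\tfrac43z^5-\tfrac53(1+4\mu)z^4+\cdots
\end{align*}
is a quintic whose roots have mean $\frac14+\mu>\frac16>e_2$. So there is exactly one zero.
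\end{proof}

\section{An energy for large perturbations}\label{s:energy}

In this section we construct a KdV integral that is comparable to $D$ with no smallness assumption. Until Section \ref{s:delta} we take $\delta=0$. Write $\zeta=(P,p)=(P,P_x)$. The \emph{oval} is the closed curve traced by $\zeta$ for $P=\bar P_0$. Define
\[
e=a^2-4(P-\beta)\big(p^2+Y(P)\big).
\]
Its variational derivative is
\begin{equation}\label{EL}
E'=2a_{xx}-(16P+8\beta)a+4I.
\end{equation}
Since $I_x=2P_xa$, the product $E'a_x$ is a total derivative. So $e$ is a conserved density of KdV.

\begin{proposition}\label{energy}
There is $\Psi\in C^1(\R^2)$ such that $e_0=e-\partial_x\Psi(\zeta)$ is smooth and comparable to $a^2+I^2$ when $\zeta$ is near the oval. If $D<\infty$, then $\sup|\zeta|$ is bounded in terms of $E[P]=\int e_0\,dx$, and
\[
C^{-1}D\le E[P]\le CD,
\]
where $C$ depends only on a bound for $\sup|\zeta|$.
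\end{proposition}

\subsection{The null Lagrangian}
By \eqref{select}, $h(P)=6Y^{-3/2}\int_{e_3}^P(s-\beta)\sqrt Y\,ds$ is analytic near $[e_3,e_2]$. It solves $h_PY+\frac32hY'=6(P-\beta)$, and therefore
\[
e-\partial_x\big[2h(\tfrac13p^3-Yp)\big]=a^2-2haI-\tfrac23h_PI^2.
\]
Along the oval, let $m=m_\pm$ be given by \eqref{mbar} at $z=\beta$. The addition formula for $\wp$ gives
\[
m_x=2\bar P_0+\beta-m^2=\bar P_0-\wp(x+x_\pm)\le e_2-e_1<0,
\]
with $x_\pm$ real. So $n=n_\pm=1/m_x$ is analytic and periodic. It satisfies
\[
n_x=2mn-2pn^2,\qquad n(mp-\tfrac14Y')+P-\beta=0.
\]
The second identity shows that $n=h$ where $p=0$. Thus $\sigma_\pm=(n_\pm-h)/(2p)$ is smooth, and the two identities give $\partial_x\sigma_\pm=-n_\pm^2-\frac23h_P$. With coefficients evaluated on the oval, this means that
\[
a^2-2haI-\tfrac23h_PI^2-\partial_x(\sigma_\pm I^2)=(a-n_\pm I)^2.
\]
The average of these two forms is definite except where $p=0$, since $(m_+-m_-)_x=-yp/(P-\beta)^2$. Take
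\[
\sigma=\tfrac12(\sigma_++\sigma_-)-\eps_1pY'(P).
\]
The last term adds $\frac12\eps_1Y'^2I^2$ where $p=0$, so the resulting form is definite on the whole oval for small $\eps_1>0$. Extend $\sigma$ smoothly, and put $\Psi=2h(\frac13p^3-Yp)+\sigma I^2$ near the oval. Then $e_0$ is comparable to $a^2+I^2$ in an open tube around the oval.

For large $|\zeta|$, put $s=|p|^{2/3}$ and $\Psi=-p(4P^2+\frac65Ps+\frac67s^2)$. Up to lower-order terms, $e_0$ is then
\[
(P_{xx}-4P^2+Ps+s^2)^2+\big(2P^2+2Ps+\tfrac13s^2\big)^2+\tfrac53s^2\big(P+\tfrac15s\big)^2+\tfrac1{45}s^4.
\]
With any $C^1$ interpolation between the two definitions,
\begin{equation}\label{large}
e_0\ge c\big(P_{xx}^2+P^4+|P_x|^{8/3}\big)-C.
\end{equation}

\subsection{A sum rule}
For $z\in\cG$ let $F(z)=\int^z(s-\beta)y(s)\,ds$, starting from an adjacent edge. By \eqref{select}, $F$ is well defined and positive.

\begin{lemma}\label{sumrule}
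Let $P$ be an ergodic potential with bounded derivatives of all orders. Let $\gamma$ be its Lyapunov exponent and $\varpi$ its density of states measure. There is $C_X>0$ such that
\begin{equation}\label{sum}
\av e=C_X\Big(\int_\Sigma|z-\beta|\,|y|\,\gamma\,dz+\pi\int_\cG F\,d\varpi\Big).
\end{equation}
If $\av e=0$, then $P$ is almost surely a translate of $\bar P_0$.
\end{lemma}

\begin{proof}
We use standard properties of $w=\av{m_+}$; see \cite{JM,Ko1}. It is analytic and $O(1+|z|^{1/2})$ in the upper half-plane. Its boundary values are $-\gamma-i\pi\varpi((z,\infty))$. As $z\to+\infty$, $w+\sqrt z$ has an expansion in odd powers of $z^{-1/2}$. The first four coefficients are nonzero multiples of the means of
\[
P,\qquad P^2,\qquad P_x^2+4P^3,\qquad P_{xx}^2+20PP_x^2+20P^4.
\]

The function $g=(w-w_0)/y$ is the Cauchy integral of $\Im g$. This density vanishes for large positive $z$ and has one sign for $z<e_3$. By monotone convergence its moments are finite, and they are given by the expansion of $g$ at $+\infty$. Hence $-\int(z-\beta)Y\,\Im g\,dz$ is an affine combination of the four means. Inserting the boundary values and integrating by parts in the gaps shows that it equals the bracket in \eqref{sum}.

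The bracket is nonnegative, so its coefficient of $\av{P_{xx}^2}$ is positive. Choose $C_X$ to make this coefficient one. The difference of the two sides of \eqref{sum} is then the mean of $c_0+c_1P+c_2P^2+c_3(P_x^2+4P^3)$. Both sides vanish at $\bar P_0$ and are stationary there under periodic variations, including dilation. Dilation gives $c_3=0$, and the other variations give $c_1=c_2=c_0=0$.

If $\av e=0$, there is no spectrum in $\cG$, and $\gamma=0$ almost everywhere on $\Sigma$. By Kotani's theorem \cite{Ko1}, the latter implies that $P$ is almost surely reflectionless. Lemma \ref{class} applies.
\end{proof}

An \emph{arc} is an $H^2$ function on a bounded interval, and its \emph{cost} is $\int e_0$. It is \emph{closed} if $\zeta$ has the same value at both ends. By approximation, the cost of a closed arc is at least its length times the right side of \eqref{sum} for its periodic extension. In particular it is nonnegative.

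\subsection{Coercivity}
\begin{proof}[Proof of Proposition \ref{energy}]
Let $U(\zeta)$ be the infimum of the costs of arcs from the oval to $\zeta$. Closed arcs have nonnegative cost, and motion along the oval is free. So $U$ is locally bounded and tends to zero at the oval. The excess
\[
\mathfrak m([x_1,x_2])=\int_{x_1}^{x_2}e_0\,dx-U(\zeta(x_2))+U(\zeta(x_1))
\]
is nonnegative and additive. If $D<\infty$, its total is $E[P]$.

On an excursion of $\zeta$ outside a large fixed disc, \eqref{large} gives $\int(1+P_{xx}^2)\le C(1+E)$. This bounds $\sup|\zeta|$.

We claim that for each $K$ there are $\ell,c>0$ such that $\mathfrak m([-\ell,\ell])\ge c$ whenever $\sup|\zeta|\le K$ and $\zeta(0)$ is outside the tube. Otherwise there are such $P_n$ with $\mathfrak m([-n,n])\to0$. By \eqref{large} a subsequence converges weakly in $H^2_{\rm loc}$ to some $P$, with $\zeta(0)$ outside the tube. The arcs of $P$ have uniformly bounded cost. Each of them minimizes the cost among arcs of any length with the same end values of $\zeta$. Hence $E'=0$, and all derivatives of $P$ are bounded.

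Averaging the translates of $P$ toward $+\infty$ or $-\infty$ gives invariant measures with $\av e=0$. By Lemma \ref{sumrule}, there are $x_n^\pm\to\pm\infty$ near which $P$ approaches a translate of $\bar P_0$ with all derivatives. Close the arc $P|_{[x_n^-,x_n^+]}$ by an arc near the oval. By minimality, the cost of this closed arc tends to zero.

Differentiating $E'=0$ gives $a_{xxx}=4(2P+\beta)a_x+4P_xa$. So $a$ is a quadratic form in the solutions of $\phi''=(2P+\beta)\phi$. Its discriminant $2aa_{xx}-a_x^2-4(2P+\beta)a^2$ is constant and tends to zero along $x_n^\pm$. Thus $a=\pm\phi^2$, and $(\phi,\phi')(x_n^\pm)\to0$. We have $\phi\not\equiv0$, since otherwise $a=I=0$ and $\zeta(0)$ is on the oval.

Cut off $\phi$ near $x_n^\pm$. This gives an approximate eigenfunction of the periodic extension, supported in one period, and hence valid for every Bloch number. So the length times $\varpi$ gives mass at least one to a shrinking neighborhood of $\beta$. By \eqref{sum} the cost is at least $\pi C_XF(\beta)-o(1)$. This contradiction proves the claim.

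By the claim, the set where $\zeta$ is outside the tube has measure at most $CE$. Using \eqref{large} on this set and the positivity of $e_0$ elsewhere, we get
\[
\int\big(a^2+\dist(\zeta,\text{oval})^2\big)dx\le CE.
\]
The left side controls $D$, by Gronwall's inequality on unit intervals and chaining. The bound $E\le CD$ is immediate.
\end{proof}

The sum rule also gives a Szeg\H o condition. Let $T_0(z)$ be the monodromy matrix of $\bar P_0$. Call a compact interval \emph{regular} if $|\tr T_0|<2$ on it. Regular intervals cover $\Sigma$ up to a countable set.

\begin{lemma}\label{szego}
If $D<\infty$, then $\log|\Im m_+(0;z+i0)|$ is integrable on every regular interval $J$.
\end{lemma}

\begin{proof}
Join both ends of $P|_{[0,R]}$ to a fixed point of the oval by arcs of bounded length and norm. Let $T$ be the monodromy of this closed arc, whose cost is bounded in $R$. Appending one period of $\bar P_0$ costs nothing. By \eqref{sum}, the integrals over $J$ of $\log^+|\tr T|$ and $\log^+|\tr TT_0|$ are bounded. On $J$ the matrix $T_0$ is uniformly conjugate to a rotation other than $\pm1$, so
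\[
\|T\|\le C(1+|\tr T|+|\tr TT_0|).
\]
Hence the transfer matrix $T_R$ across $[0,R]$ satisfies $\int_J\log\|T_R\|\le C$.

Let $m_R$ be the value at $0$ of the Riccati solution that equals $-i$ at $R$. Then $-m_R$ is a Herglotz function, $m_R\to m_+$, and $|\Im m_R|\ge c\|T_R\|^{-2}$ on $J$. The logarithmic integral of the density of a measure is upper semicontinuous under weak convergence \cite[\S5]{KS}. This gives the result.
\end{proof}

\subsection{The energy for $\delta>0$}\label{s:delta}
Fix $\chi\in C_c^\infty$ with integral one, whose Fourier transform has double zeros at the nonzero multiples of $2\pi/X$. Put $Z=(\chi e^{2\pi i\cdot/X})*P$. For $P=\bar P_\delta$ this is $Z_\delta e^{2\pi ix/X}$, where the first Fourier coefficient $Z_\delta$ is nonzero. Let $\varsigma\in C_c^\infty(\C\setminus\{0\})$ equal one near the circle $|Z|=|Z_0|$. Define
\[
\theta=\frac X{2\pi}\arg\frac Z{Z_\delta},\qquad
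\Upsilon=\varsigma(Z)\frac{(\bar P_\delta-\bar P_0)(\theta)}\delta,\qquad P^\natural=P-\delta\Upsilon.
\]
The map $P\mapsto P^\natural$ sends translates of $\bar P_\delta$ to translates of $\bar P_0$. It preserves the distances $d_k$ to these two families up to a factor $1+O(\delta)$. From now on $E$ means $E[P^\natural]$, and Proposition \ref{energy} applies to it.

A solution of \eqref{P} satisfies $P^\natural_t=-a[P^\natural]_x+\delta\mathcal R$, where
\[
\mathcal R=\hat c_\delta P_x-P_{xx}-P_{xxxx}-\Upsilon_t-(\Upsilon_{xx}-12P\Upsilon+6\delta\Upsilon^2)_x
\]
and $\Upsilon_t$ is computed from \eqref{P}. Both $\mathcal R$ and $E'[P^\natural]$ vanish on the translates of $\bar P_\delta$. If $W$ is the difference between $P$ and the optimal translate at $x$, they equal $-W''''$ and $2W''''$ up to $O(d(x))$ in $L^2(x-1,x+1)$. Therefore
\begin{equation}\label{garding}
\frac{dE}{d\tau}=\cD:=\int E'[P^\natural]\,\mathcal R\,dx\le-cD_4+CD,
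\end{equation}
with constants depending only on a bound for $\|d\|_\infty$.

\section{Averaging for large perturbations}\label{s:average}

In this section we prove that the eigenvalues of any solution with bounded $D$ follow the drift $\dr$, and that at most times they control its amplitude.

\begin{proposition}\label{average}
Let $\delta_n\to0$. Let $P_n$ solve \eqref{P} with $\delta=\delta_n$ for $0\le\tau\le\tau_n$, where $\tau_n$ is bounded, and suppose that $D\le D_*$.
\begin{itemize}
\item[(i)] For $h\in C_c^\infty(\cG)$, the number of eigenvalues $z_j$ in the support of $h$ is bounded. Uniformly in $\tau$,
\[
\sum_jh(z_j(\tau))-\sum_jh(z_j(0))-\int_0^\tau\sum_j(h'\dr)(z_j)\,d\tau'\to0.
\]
\item[(ii)] Suppose that all the spectra lie in a closed set $\mathcal F$, and that every breather with eigenvalue in $\mathcal F$ has $\sup d<\eps$. Then the measure of $\{\tau:\|d\|_\infty\ge2\eps\}$ tends to zero.
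\end{itemize}
\end{proposition}

By (i), the eigenvalue counting measures converge along a subsequence, vaguely in $\cG$ and uniformly in $\tau$, to a solution of $\partial_\tau\nu+\partial_z(\dr\nu)=0$. The spectra are bounded above, and backward orbits of $\dr$ move away from the edges. So $\nu(\tau)$ is the image of $\nu(0)$ under the flow of $\dr$.

\subsection{An invariant measure}
Extend $P_n$ to $t\in\R$ by keeping it constant outside its time interval. Let $\cX$ be the closure of the set of all space-time translates of the $P_n$, for locally uniform convergence of $P$ and $P_x$. It is compact, since $P_n$ and $\partial_tP_n$ are locally bounded in $H^2$ and $H^{-2}$. On $\cX$ we compute $d_k$ relative to $\bar P_0$. Let $\cX'$ be the open subset where $d\not\equiv0$. Define measures on $\cX'$ by
\[
\int f\,d\nn_n=\delta_n\int_0^{\tau_n/\delta_n}\!\!\int_\R f\big(P_n(x+\cdot,t+\cdot)\big)\,dx\,dt.
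\]
A compact subset of $\cX'$ is covered by finitely many sets $\{d_0(0,t)>\eps\}$, and these have bounded measure because $D\le D_*$. So a subsequence converges vaguely to a Radon measure $\nn$.

The ends of the time interval contribute $O(\delta_n)$ on compact sets. Hence $\nn$ is invariant under translations in $x$ and $t$. It is carried by solutions of KdV with $D(t)\le D_*$ for all $t$. By \eqref{garding} and lower semicontinuity, $\int d_4(0,0)^2d\nn<\infty$.

Let $x_c(P)$ be the median of the integrable function $x\mapsto\int e^{-|t|}d(x,t)^2dt$, and put $\cX_1=\{0\le x_c<1\}$. Translation invariance gives
\begin{equation}\label{mass}
\int f\,d\nn=\int_{\cX_1}\int_\R f\big(P(x+\cdot,\cdot)\big)\,dx\,d\nn.
\end{equation}

\begin{lemma}\label{rigid}
For $\nn$-almost every $P$, the function $P$ is a breather.
\end{lemma}

\begin{proof}
\emph{Step 1: recurrence.} By \eqref{mass}, $\int e^{-|t|}D_4(t)\,dt$ is integrable over $\cX_1$. This regularity justifies the conservation law for $e_0$, whose flux vanishes quadratically on the cnoidal wave. So for almost every $P$ the energy is constant in $t$ and positive. Moreover, the sets $\cX_1\cap\{E\ge\eps\}$ have finite measure.

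Shift time by one, and then shift $x$ by the integer that returns $P$ to $\cX_1$. This map preserves $\nn$ and each of these sets. Poincar\'e's recurrence theorem applies to any measurable function with values in a separable metric space. So for almost every $P$ there are points $(x_n,t_n)$, with $t_n\to\infty$, such that:
\begin{itemize}
\item $P(x_n+\cdot,t_n+\cdot)\to P$ in $\cX$;
\item $m_\pm^n:=m_\pm(x_n,t_n;\cdot+i0)$ converges almost everywhere to $m_\pm^0:=m_\pm(0,0;\cdot+i0)$;
\item $\log|\Im m_+^n|\to\log|\Im m_+^0|$ in $L^1$ of every regular interval.
\end{itemize}
The last item uses Lemma \ref{szego}. Put $N_n=|x_n|+t_n$. We may assume that $(x_n,t_n)/N_n\to(s_1,s_2)\ne0$.

\emph{Step 2: growth off the real axis.} For $\Im z\ne0$ let
\[
\Theta_n^\pm(z)=\log\frac{\psi_\pm(x_n,t_n)}{\psi_\pm(0,0)}=\int_{(0,0)}^{(x_n,t_n)}m_\pm\,dx+\big(4(P-z)m_\pm-2P_x\big)dt.
\]
The Herglotz property gives $|\Theta_n^\pm|\le CN_n/|\Im z|$ for bounded $z$. By \eqref{dich} and \eqref{wron}, $m_\pm$ differs by $O(d)$ from its value for the nearest cnoidal wave. Integrate along the path through $(R,0)$ and $(R,t_n)$, and average over $R\in[2N_n,3N_n]$. Since $D\le D_*$, formula \eqref{mbar} gives $\Theta_n^\pm=\pm(x_nw_0+2t_ny)+O(N_n^{1/2})$. Thus
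\begin{equation}\label{growth}
\Theta_n^\pm/N_n\to\pm\Lambda,\qquad\Lambda=s_1w_0+2s_2y.
\end{equation}
The function $\Lambda$ is not constant, because $w_0\sim-z^{1/2}$ and $y\sim2z^{3/2}$.

\emph{Step 3: $P$ is reflectionless.} Fix a regular interval $J$. For almost every $z\in J$, the Wronskians of the pairs $(\psi_+,\bar\psi_+)$, $(\psi_+,\psi_-)$ and $(\bar\psi_+,\psi_-)$ are independent of $(x,t)$. The first two are nonzero. The third is nonzero on $J'=\{z\in J:m_-^0\ne\overline{m_+^0}\}$. By Step 1,
\[
\Re\Theta_n^+=\tfrac12\log\frac{\Im m_+^0}{\Im m_+^n}\to0\ \text{ in }L^1(J),\qquad e^{2\Theta_n^+}\to1\ \text{ a.e. on }J'.
\]

Both $e^{\Theta_n^+}$ and $e^{-\Theta_n^+}$ are affine in a Herglotz function, with entire coefficients. For fixed $n$ they are therefore bounded in $L^{1/2}(J+i\eps)$ as $\eps\downarrow0$. So $\Re\Theta_n^+$ attains its boundary values in $L^1(J)$.

Let $C_n$ be the Cauchy integral over $J$ with the same real part on $J$. Then $|C_n|\le o(1)/|\Im z|$, and $C_n\to0$ in measure on $J$ by Kolmogorov's inequality. By reflection, $\Xi_n=\Theta_n^+-C_n$ extends analytically across the interior of $J$, and is imaginary there. The bound $|\Xi_n|\le CN_n/|\Im z|$ makes $\Xi_n/N_n$ a normal family: apply the maximum principle on a disc with real diameter $[z_1,z_2]$ after multiplying by $(z-z_1)(z-z_2)$.

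By \eqref{growth}, $\Xi_n/N_n$ converges with its derivatives to the nonconstant function $\Lambda$ inside $J$. Integration by parts shows that $e^{2\Xi_n}\to0$ weakly in $L^2(J)$. But $e^{2\Xi_n}\to1$ in measure on $J'$. So $J'$ has measure zero.

\emph{Step 4: there is one eigenvalue.} The essential spectrum of $H$ is $\Sigma$. Let $z_0\in\cG$ be an eigenvalue, and let its normalized eigenfunction $\phi$ evolve by \eqref{lax}. The spectrum is independent of $t$. By Step 1, $\phi(\cdot,0)$ is an approximate eigenfunction for $P(x_n+\cdot,t_n)$. Hence $\phi(x_n+\cdot,t_n)\to\phi(\cdot,0)$ up to signs.

Let $T_n(z)$ be the transfer matrix from $(0,0)$ to $(x_n,t_n)$. Choose Cauchy data $V_\pm(z)$ for $\psi_\pm$ that are analytic and nonzero near $z_0$. The functions $N_n^{-1}\log|T_nV_\pm|$ are subharmonic, and bounded above by Gronwall's inequality. They tend to zero at $z_0$. Off the real axis they tend to $\pm\Re\Lambda$, which is harmonic near $z_0$. The mean value inequality gives $\pm\Re\Lambda(z_0)\ge0$.

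By \eqref{S}, this says that $s_1S(z_0)+4s_2=0$. Since $S$ is injective, there is at most one eigenvalue. There is at least one, by Lemma \ref{class} and $E>0$.
\end{proof}

\subsection{Proof of the averaging statement}
\begin{proof}[Proof of Proposition \ref{average}]
(i) Apply \eqref{local} to a normalized eigenfunction $\phi_j$ times a cutoff of slope $O(1/R)$. It shows that the mass of $\phi_j$ at distance more than $R$ from $\{d_0>\eps_0\}$ is $O(R^{-2})$. For fixed $R$, the $R$-neighborhood of this set has bounded measure. The kernel of a spectral projection onto a bounded interval is bounded. So the number of eigenvalues in the support of $h$ is bounded.

Define, at $t=0$,
\[
f(P)=\int\chi(x)\sum_jh'(z_j)\Big[2P_{xx}\big(\phi_j^2+(\phi_j^2)_{xx}\big)-\dr(z_j)\phi_j^2\Big]dx.
\]
Written in terms of the kernels of $h'(H)$ and $(h'\dr)(H)$, this is a continuous function on all of $\cX$. By \eqref{zdot}, $\int f\,d\nn_n$ is the expression in (i) at $\tau=\tau_n$. By the first paragraph, all but $O(R^{-2})$ of $\int|f|\,d\nn_n$ comes from a compact subset of $\cX'$. Hence $\int f\,d\nn_n\to\int f\,d\nn$.

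Apply \eqref{mass} to long time averages of $f$. By Lemmas \ref{rigid} and \ref{formula}, the inner integral tends to zero. It is bounded, and vanishes outside a set $\{E\ge\eps\}$. So $\int f\,d\nn=0$. The convergence is uniform in $\tau$ because the argument applies to every subsequence and every choice of $\tau_n$.

(ii) By strong resolvent convergence, $\nn$ is carried by breathers with eigenvalue in $\mathcal F$. For each $R$, the set $\{d(0,0)\ge\eps,\ d_4(0,0)\le R\}$ is compact in $\cX'$, by Rellich's theorem. It is $\nn$-null, so its $\nn_n$-measure tends to zero. By \eqref{garding}, the set $\{d_4(0,0)>R\}$ has $\nn_n$-measure $O(R^{-2})$. Finally, $\|d\|_\infty\ge2\eps$ implies $d\ge1.2\,\eps$ on an interval of length two, and replacing $\bar P_\delta$ by $\bar P_0$ changes $d$ by $O(\delta)$.
\end{proof}

\section{Damping and low-frequency estimates}\label{s:damping}

In this section we derive estimates that are uniform in $\delta$ and do not require $D$ to be small. Let
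\[
\cP(K,\eta)=\{P:\ D<\infty,\ \|d\|_\infty\le K,\ \dist(z_*,\sigma(H))\ge\eta\}.
\]
Constants may depend on $K$ and $\eta$, but not on $D$ or $\delta$. When $\|d\|_\infty$ is small, \eqref{local} lets us take $K$ and $\eta$ depending only on $X$. We write $\bar P=\bar P_\delta$, and $L_\delta$ for the linearization of \eqref{P} about $\bar P$.

\subsection{Local fields}
Call an operator $(gW)(x)=\int g(x,h)W(x+h)\,dh$ \emph{admissible} if $g\bar P'=0$ and the kernel is smooth, $X$-periodic in $x$, and $O(e^{-c|h|^{2/3}})$ with all derivatives. Kernels may depend on $\delta$, with uniform bounds and a limit as $\delta\to0$.

A \emph{field} is a map $P\mapsto\Phi[P]$ that commutes with translations and satisfies, on each $\cP(K,\eta)$,
\[
\Phi[P](x)=\Phi^\sharp(P-\bar P)(x)+O\big(|(P-\bar P)(x+\cdot)|_2^2\big)
\]
for some admissible $\Phi^\sharp$. The same expansion then holds about every translate of $\bar P$. So a field is $O(d)$ pointwise, and two fields with the same linearization differ by $O(d^2)$.

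Every admissible $g$ is the linearization of the field
\[
\Phi_g[P](x)=\varsigma(Z(x))\int g(\theta(x),h)\big(P(x+h)-\bar P(\theta(x)+h)\big)dh.
\]
The variation of $\theta$ drops out because $g\bar P'=0$. Moving derivatives onto the kernels shows that $\partial_x^j\Phi_g$ and $\partial_t\Phi_g$ are also fields, with linearizations $\partial_x^jg$ and $gL_\delta$.

The phase $\theta$ is undefined where the perturbation is large. The spectral hypothesis supplies a substitute. Let $\vartheta$ be the Pr\"ufer angle of $\psi_+$ at $z=z_*$, so that $(\psi_+,\psi_+')=r(\cos\vartheta,\sin\vartheta)$. Define
\[
\rho=\chi*(P,\vartheta_x,P^2)^T-\text{const},
\]
with the constant chosen so that $\rho[\bar P]=0$. Let $\ee=(0,0,1)^T$.

\begin{lemma}\label{balance}
The components of $\rho$ are fields, and $\rho_t=j_x+\delta s\,\ee$ for some fields $j$ and $s$.
\end{lemma}

\begin{proof}
For $P$ and $P^2$ this follows from \eqref{P} by integration by parts, with $s=2\chi*(P_x^2-P_{xx}^2)$. For the angle we have
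\[
\vartheta_x=(2P+z_*)\cos^2\vartheta-\sin^2\vartheta,\qquad(\log r)_x=(1+2P+z_*)\sin\vartheta\cos\vartheta.
\]
By \eqref{dich} and \eqref{wron}, $\vartheta(x)$ modulo $\pi$ is Lipschitz in $P(x+\cdot)$ for the norm $|\cdot|_2$. By the equation for $r$, so is $\psi_+(x+\cdot)^2/r(x)^2$, with values in an exponentially weighted $C^2$ space on $[0,\infty)$. Inserting this in \eqref{wron} gives a first-order expansion of $\vartheta$ with quadratic remainder. So $\rho_2$ is a field.

By \eqref{wron}, $j_2=\chi*\vartheta_t=-2\int kP_t\,dx'$, where
\[
k(x')=\psi_+(x')^2\int_{-\infty}^{x'}\chi(x-x'')\,r(x'')^{-2}dx''.
\]
The kernel $k$ is Lipschitz in $P$ in the same weighted $C^2$ sense, and it is smooth for $P=\bar P$. We have $P_t=L_\delta(P-\bar P)+6((P-\bar P)^2)_x$. Two integrations by parts show that $j_2$ is a field.
\end{proof}

\subsection{Bloch fibers}
We work modulo $\bar P'$. Write a Bloch function with number $\xi\ne0$ as
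\[
W=e^{i\xi x}\Big(v+\frac\kappa{i\xi}\bar P'\Big),\qquad v\text{ periodic},\quad v\perp\bar P',\qquad \|W\|_k^2=\|v\|_{H^k}^2+|\kappa|^2.
\]
Modulo $\bar P'$, this tends to $v+\kappa x\bar P'$ as $\xi\to0$. We use that limit to define the fiber at $\xi=0$. Periodic operators that annihilate $\bar P'$, including $L_\delta$ and all admissible operators, act continuously in $\xi$ in the coordinates $(v,\kappa)$. By continuity, the eigenvalues of $L_0$ on the fiber at $0$ have the multiplicities stated in (A1). The resolvents of $L_\delta$ are norm continuous at $\delta=0$ in every Sobolev space, since the symbol of $1+\partial_x^3+\delta\partial_x^4$ grows at least cubically, uniformly in $\delta$.

Let $E^\sharp$ and $\cD^\sharp$ be the quadratic parts of $E$ and $\cD$ at $\bar P$, extended to Hermitian forms on the fibers. By Proposition \ref{energy}, $E^\sharp$ is comparable to $\|\cdot\|_2^2$, because the linearization of $I$ vanishes only on multiples of $\bar P'$. From \eqref{garding},
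\begin{equation}\label{quad}
2\Re E^\sharp(L_\delta W,W)=\delta\cD^\sharp(W),\qquad\cD^\sharp(W)\le-c\|W\|_4^2+C\|W\|_2^2.
\end{equation}
Thus $L_0$ is skew-adjoint for $E^\sharp$, with compact resolvent. Apply \eqref{quad} to an eigenfunction of $L_\delta$, divide by $\delta$, and let $\delta\to0$. By (A1) and (S1),
\begin{equation}\label{diagonal}
\cD^\sharp(f)=2\Re\lambda_1\,E^\sharp(f)\le-cE^\sharp(f)\qquad(\delta=0)
\end{equation}
for every eigenfunction $f$ of $L_0$ with $\xi\ne0$. The inequality passes to limits of eigenfunctions as $\xi\to0$.

For a field $\Phi$ and $W$ in the fiber at $0$, the function $\Phi^\sharp W$ is periodic. Let $\bar\Phi(W)$ be its mean. By the choice of $\chi$, the functions $\rho^\sharp W$ and $j^\sharp W$ are constant. The functionals $\bar\rho_1,\bar\rho_3$ are independent on periodic $W$. The functional $\bar\rho_2$ vanishes on periodic $W$, and $\bar\rho_2(x\bar P')=\av{\vartheta_x[\bar P]}=-\pi/X$. At $\delta=0$ all three vanish on the range of $L_0$, by Lemma \ref{balance}. Hence \emph{$\bar\rho$ is a system of coordinates on $\ker L_0$}.

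\subsection{The relaxation system}
\begin{lemma}\label{homol}
Let $\Phi$ be a field and let $b$ range over a bounded interval. For small $\delta$ there are $\mathbf c\in\R^3$ and admissible $g,g_1$ such that
\[
\Phi=\mathbf c\cdot\rho+(\partial_t-\delta b)\Phi_g+\partial_x\Phi_{g_1}+O(d^2).
\]
They are continuous in $b$ and converge as $\delta\to0$. In the limit, $\bar\Phi=\mathbf c\cdot\bar\rho$ on $\ker L_0$.
\end{lemma}

\begin{proof}
At $\delta=0$, a functional on the fiber at $0$ is uniquely of the form $\mathbf c\cdot\bar\rho+l\circ L_0$, with $l$ vanishing on $\ker L_0$. By continuity of the resolvents we can also solve
\[
\bar\Phi=\mathbf c\cdot\bar\rho+l\circ(L_\delta-\delta b).
\]
Here $l(W)=\av{fv}+c'\kappa$, with $f\perp\bar P'$ smooth uniformly in $\delta$. For a suitable constant $c''$, this is the mean of the admissible operator $gW=\chi*(fW+c''(\bar P'W)_x)$.

The field $\Phi-\mathbf c\cdot\rho-(\partial_t-\delta b)\Phi_g$ now has mean functional zero. Let $N(x,x')$ be the integral kernel of its linearization. Vanishing of the mean on periodic $W$ says that $\int N(x,x')\,dx=0$. So $\int_{-\infty}^xN(x'',x')\,dx''$ is the kernel of an operator $g_1$ with the required decay, and $\partial_xg_1=N$. The function $g_1\bar P'$ is constant. The constant is the mean of $N(x\bar P')$, which is zero. So $g_1$ is admissible.
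\end{proof}

Apply the lemma to the source $s$. By the intermediate value theorem we can choose $b$ equal to the third component of $\mathbf c$. Replace $\rho_3$ by $\rho_3-\delta\Phi_g$, and $j_3$ by $j_3+\delta\Phi_{g_1}$. Then
\begin{equation}\label{relax}
\rho_t=j_x+\delta B\rho+\delta\,O(d^2)\,\ee,\qquad B=\ee\,\mathbf c^T.
\end{equation}
Lemma \ref{homol} remains valid for the new $\rho$. Let $B_0$ be the limit of $B$, and define $A_0$ by $\bar j=A_0\bar\rho$ on $\ker L_0$.

Let $f_1,f_2,f_3\in\ker L_0$ be limits, as $\xi\to0$, of the $E^\sharp$-orthonormal eigenfunctions in (A2). An eigenfunction satisfies $\lambda\rho^\sharp f=\partial_xj^\sharp f$. Multiply by $e^{-i\xi x}/(i\xi)$, take the mean, and let $\xi\to0$. This gives
\[
A_0\bar\rho(f_i)=\alpha_i\bar\rho(f_i),
\]
and we may take the $f_i$ real.

By \eqref{relax}, $L_\delta$ acts as $\delta B$, in the coordinates $\bar\rho$, on the invariant subspace that continues $\ker L_0$. By \eqref{quad} and \eqref{diagonal},
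\begin{equation}\label{sub}
\text{in the eigenbasis of $A_0$, the diagonal entries of $B_0$ are }\tfrac12\cD^\sharp(f_i)<0.
\end{equation}
In particular $b=\tr B$ is negative and bounded away from zero. Replacing $\rho_3$ by $\mathbf c\cdot\rho/b$, we may assume that $B=\diag(0,0,b)$.

\subsection{The damping estimate}
For $R\ge1$, let $\Pi$ be the Fourier projection onto $|\xi|\le R\delta$.

\begin{proposition}\label{damping}
There are $\eps,c>0$, depending only on $X$, with the following property. Given $K$ and $\eta$, for $R$ large and then $\delta$ small, there is a functional $\cE$ with $\frac12E\le\cE\le2E$ on $\cP(K,\eta)$. Along solutions in $\cP(K,\eta)$,
\begin{align}
d\cE/d\tau&\le C(K',\eta)\,\cE&&\text{when }\|d\|_\infty\le K',\label{rough}\\
d\cE/d\tau&\le-c\,\cE+C\|\Pi\rho\|_{L^2}^2&&\text{when }\|d\|_\infty\le\eps.\label{fine}
\end{align}
The constant $C(K',\eta)$ is independent of $K$, $R$ and $\delta$.
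\end{proposition}

\begin{proof}
By \eqref{diagonal}, $\cD^\sharp$ has negative diagonal entries in an eigenbasis of $L_0$. We remove the off-diagonal entries with two correctors.

\emph{Step 1: the triple eigenvalue.} Let $r_i$ and $J_i$ be the components of $\rho$ and $j$ in the eigenbasis of $A_0$. Then $\partial_tr_i=\partial_xJ_i+\delta O(d)$. For constants $\kappa_{ij}$, put
\[
\cK_1=\delta\sum_{i<j}\kappa_{ij}\int r_i\,\partial_x^{-1}(1-\Pi)r_j\,dx,\qquad
\Omega=\sum_{i<j}\kappa_{ij}\int(r_iJ_j-J_ir_j)\,dx.
\]
The operator $\delta\partial_x^{-1}(1-\Pi)$ has norm at most $1/R$. Hence
\begin{equation}\label{K1}
|\cK_1|\le CD/R,\qquad d\cK_1/d\tau=\Omega+O\big(D/R+D^{1/2}\|\Pi\rho\|_{L^2}\big).
\end{equation}

Take $\delta=0$. The form $\Omega^\sharp$ vanishes on an eigenfunction with eigenvalue $\lambda\ne0$, because $r_i^\sharp f=\lambda^{-1}\partial_xJ_i^\sharp f$ and $\bar\lambda=-\lambda$. On $\sum c_if_i$ it equals $\sum_{i<j}\kappa_{ij}(\alpha_j-\alpha_i)\Re(\bar c_ic_j)$. By (A2) we can choose the $\kappa_{ij}$ so that
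\[
\cQ=\cD^\sharp+\Omega^\sharp
\]
is diagonal on $\ker L_0$. Then $\cQ$ is negative definite on every eigenspace of $L_0$, in every fiber.

\emph{Step 2: distinct eigenvalues.} Fix $\xi$ and $\delta=0$, and let $(f_i,\lambda_i)_{i\ge1}$ be an $E^\sharp$-orthonormal eigenbasis. Let $V$ be the span of the first $n$ vectors, taken to be a sum of eigenspaces. By \eqref{quad} and compactness, $\cQ\le-c\|\cdot\|_4^2$ on $V^\perp$ if $n$ is large. Define a Hermitian form of finite rank by
\[
\cK(f_i,f_j)=-\cQ(f_i,f_j)/(\lambda_i+\bar\lambda_j)\qquad\text{if }\lambda_i\ne\lambda_j,\quad\min(i,j)\le n,\quad\max(i,j)\le n',
\]
and by zero otherwise. The form $\cQ+2\Re\cK(L_0\cdot,\cdot)$ is negative definite on $V$ and on $V^\perp$. Its cross terms tend to zero as $n'\to\infty$, because $\cQ(f_i,\cdot)$ is bounded for $\|\cdot\|_2$. So for large $n'$,
\begin{equation}\label{negative}
\cQ(W)+2\Re\cK(L_\delta W,W)\le-c\|W\|_4^2.
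\end{equation}
Keep $\cK$ fixed in the coordinates $(v,\kappa)$. Then \eqref{negative} persists for nearby $\xi$ and small $\delta$.

Cover the circle of Bloch numbers by finitely many such neighborhoods. Take a subordinate partition of unity $\sum\chi_l^2=1$ of Gevrey class $3/2$. Each $\cK$ is a finite signed sum of squared moduli of functionals $\av{fv}+c'\kappa$, with $f\perp\bar P'$ smooth. The operator
\[
gW=\chi_l(-i\partial_x)\big(fW+c'\av{\bar P'^2}^{-1}(\bar P'W)_x\big)
\]
is admissible, and acts on the fibers as $\chi_l(\xi)$ times this functional. Let $\cK_2$ be the corresponding signed sum of the integrals $\int|\Phi_g|^2dx$. Define
\[
\cE=E+\cK_1+\delta\cK_2.
\]
Both $\cK_2$ and $d\cK_2/dt$ are sums of integrals of products of two fields, so they are $O(D)$. Together with \eqref{garding}, \eqref{K1} and Proposition \ref{energy}, this gives $\frac12E\le\cE\le2E$ and \eqref{rough}.

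\emph{Step 3: the nonlinear error.} Let $\|d\|_\infty\le\eps$. Then $\theta$ lifts to a diffeomorphism of $\R$, and $\theta_x-1$ and its derivatives are $O(d)$. Define functions of the variable $\theta$ by
\[
v(\theta(x))=P(x)-\bar P(\theta(x)),\qquad\psi(\theta(x))=\theta(x)-x,\qquad W=v+\psi\bar P'.
\]
Let $\mathcal N$ be the integral of $\|W\|_4^2$ over the fibers. Separating the low and high frequencies of $\psi$ gives
\[
\mathcal N\le C\big(\|v\|_{H^4}^2+\|\psi'\|_{H^4}^2\big)\le CD_4.
\]

Fix $x$, write $\theta=\theta(x)$, and compare the two functions of $h$
\[
P(x+h)-\bar P(\theta+h)\qquad\text{and}\qquad W(\theta+h)-\psi(\theta)\bar P'(\theta+h).
\]
By Taylor's formula they differ by $O(d(x)^2e^{C\sqrt{|h|}})$. Their derivatives of order at most four at $h=0$ differ by $O(d(x))\big(d(x)+\sum_{i\le4}|v^{(i)}(\theta)|\big)$. Consequently every field equals its linearization applied to $W$ and evaluated at $\theta(x)$, up to an error $O(\eps D_4^{1/2})$ in $L^2$. The same holds for $\mathcal R$, $E'[P^\natural]$, $I[P^\natural]$ and $\partial_x^ia[P^\natural]$ with $i\le2$.

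Near the oval, Gronwall's inequality and chaining give $D_4\le C(\|a[P^\natural]\|_{H^2}^2+\|I[P^\natural]\|_{L^2}^2)$. Hence $D_4\le C\mathcal N$ for small $\eps$. By Plancherel's theorem and \eqref{negative},
\[
\cD+\Omega+d\cK_2/dt\le-c\mathcal N+C\eps D_4\le-c'D_4.
\]
Now \eqref{K1} and Young's inequality give \eqref{fine}.
\end{proof}

\subsection{Low frequencies}
\begin{proposition}\label{low}
Suppose that $\|d(0)\|_{L^1}\le M$. Suppose also that, for $0\le\tau\le\tau_*$, the solution lies in $\cP(K,\eta)$ and satisfies $D\le D_*(1+\tau)^{-1/2}$. Then, for small $\delta$,
\[
\|\Pi\rho\|_{L^2}^2\le C\delta(1+\tau)^{-1/2},\qquad0\le\tau\le\tau_*.
\]
The constant $C$ and the bound on $\delta$ depend only on $M,K,\eta,D_*,R$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{homol} twice, component by component:
\begin{align*}
j&=A\rho+(\partial_t-\delta B)\Phi_1+\partial_x\Phi_2+O(d^2),\\
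A\Phi_1+\Phi_2&=A'\rho+(\partial_t-\delta B)\Phi_3+\partial_x\Phi_4+O(d^2).
\end{align*}
Here $A\to A_0$ as $\delta\to0$. Let $U$ be the Fourier transform of $\rho-\partial_x\Phi_1-\partial_x^2\Phi_3$, and put $\omega=\xi/\delta$. For $|\omega|\le R$, equation \eqref{relax} becomes
\begin{equation}\label{ode}
\partial_\tau U=\mathcal MU+O(\delta^2|\omega|^3)\hat f+O(|\omega|D)+O(D)\,\ee,\qquad\mathcal M=B+i\omega A-\delta\omega^2A',
\end{equation}
where $\|f\|_{L^2}\le CD^{1/2}$. Also $|U(0)|\le CM$.

The matrix $A$ has distinct real eigenvalues $\alpha_i'$. In its eigenbasis, $B$ has rank one and, by \eqref{sub}, a negative diagonal. After rescaling the basis vectors, $B=-\mathbf b\mathbf b^T$ with all $\mathbf b_i\ne0$. Let $N$ be the antisymmetric matrix with $N_{ij}=\mathbf b_i\mathbf b_j/(\alpha_i'-\alpha_j')$. Then $NA-AN=\diag(\mathbf b_i^2)-\mathbf b\mathbf b^T$. For small $\eps_2=\eps_2(R)$ and small $\delta$, the form $|U|^2+i\eps_2\omega\,U^*NU$ therefore decays at rate $c\omega^2$ under $\partial_\tau U=\mathcal MU$. So
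\[
|e^{\tau\mathcal M}|\le Ce^{-c\omega^2\tau},\qquad|e^{\tau\mathcal M}\ee|\le C\big(e^{-c\tau}+|\omega|e^{-c\omega^2\tau}\big).
\]
The second bound follows from the first, since $\mathcal M\ee=b\,\ee+O(\omega)$ and $b<0$.

The norm of $|\omega|^ke^{-c\omega^2\tau}$ in $L^2(|\xi|\le R\delta)$ is at most $C\delta^{1/2}(1+\tau)^{-1/4-k/2}$. Duhamel's formula for \eqref{ode} bounds the norm of $U$ in this space by a constant times
\[
\frac{\delta^{1/2}}{(1+\tau)^{1/4}}+\delta^{1/2}\int_0^\tau\frac{D(\tau')\,d\tau'}{(1+\tau-\tau')^{3/4}}+\delta^2\int_0^\tau\frac{D(\tau')^{1/2}\,d\tau'}{(1+\tau-\tau')^{3/2}}.
\]
This is $O(\delta^{1/2}(1+\tau)^{-1/4})$. Finally, $\|\Pi(\partial_x\Phi_1+\partial_x^2\Phi_3)\|_{L^2}\le C\delta D^{1/2}$.
\end{proof}

\section{Proof of the Main Theorem}\label{s:proof}

We now combine the estimates in a continuity argument.

\begin{proof}[Proof of Theorem \ref{main}]
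Let $z_*$ be as in Proposition \ref{sign}, and $\eps,c$ as in Proposition \ref{damping}. Decrease $\eta$ so that $[z_*-\eta,z_*+\eta]\subset(e_3,e_2)$.

\emph{Step 1: constants determined by the data.} By \eqref{hyp}, $E(0)\le C(M)$. There is $z^+=z^+(M)>e_1$ such that the initial spectrum lies in
\[
\mathcal F_0=\{z\le z^+:|z-z_*|\ge\eta\}\subset\mathcal F_1=\{z\le z^++1:|z-z_*|\ge\eta/2\}.
\]
By \eqref{size}, there is $K_0$ such that breathers with eigenvalue in $\mathcal F_1$ have $\sup d<K_0/2$. There is also a closed neighborhood $\mathcal F_2\subset\mathcal F_0$ of $\Sigma$ such that breathers with eigenvalue in $\mathcal F_2$ have $\sup d<\eps/2$.

By Proposition \ref{sign}, the flow of $\dr$ preserves $\mathcal F_0\cap\cG$ and carries it into the interior of $\mathcal F_2$ from some time $\tau_1$ on. The numbers $K_0$ and $\tau_1$ depend only on $M$ and $\eta$.

\emph{Step 2: averaging.} Let $D_*$ be a constant to be chosen, and suppose that
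\begin{equation}\label{boot}
D(\tau)\le D_*(1+\tau)^{-1/2}\qquad\text{for }0\le\tau\le\tau_*.
\end{equation}
Then $\|d\|_\infty\le K=K(D_*)$. In what follows all times lie in $[0,\tau_*]$, and $\delta$ is small in terms of $M$, $\eta$ and $D_*$ only.

Suppose that the spectrum lies in $\mathcal F_0$ at some time $\tau_0$. Then it lies in $\mathcal F_1$ on $[\tau_0,\tau_0+2\tau_1]$, and in $\mathcal F_2$ on $[\tau_0+\tau_1,\tau_0+2\tau_1]$. Indeed, a sequence of counterexamples with $\delta_n\to0$ would contradict the transport of eigenvalues given by Proposition \ref{average}(i). By induction, the spectrum lies in $\mathcal F_1$ at all times, and in $\mathcal F_2$ for $\tau\ge\tau_1$. In particular the solution stays in $\cP(K,\eta/2)$.

By Proposition \ref{average}(ii), every unit interval of $\tau$ has an exceptional subset of measure $o(1)$, uniformly as $\delta\to0$, outside which
\[
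\|d\|_\infty\le K_0,\qquad\text{and}\qquad\|d\|_\infty\le\eps\ \text{ if }\tau\ge\tau_1.
\]

\emph{Step 3: closing the estimate.} Fix $R$ and $\cE$ as in Proposition \ref{damping} for $\cP(K,\eta/2)$. By Propositions \ref{damping} and \ref{low},
\[
d\cE/d\tau\le\gamma(\tau)\,\cE+C(D_*)\,\delta(1+\tau)^{-1/2}.
\]
On the exceptional set, $\gamma=C(K,\eta/2)$. Off that set, $\gamma=C(K_0,\eta/2)$ for $\tau<\tau_1$, and $\gamma=-c$ for $\tau\ge\tau_1$. For small $\delta$ we therefore have
\[
\int_{\tau'}^\tau\gamma\le C_0-\tfrac c2(\tau-\tau'),
\]
with $C_0$ independent of $D_*$. Gronwall's inequality gives
\begin{equation}\label{final}
E(\tau)\le C_1e^{-c\tau/2}+C(D_*)\,\delta(1+\tau)^{-1/2},
\end{equation}
where $C_1$ depends only on $M$ and $\eta$.

Take $\delta$ so small that $C(D_*)\delta\le1$. Then $E\le C_1+1$. By Proposition \ref{energy}, $D\le C_2E$ with $C_2$ independent of $D_*$. Now choose $D_*$ so large that $D(0)\le\frac12D_*$ and
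\[
C_2\big(C_1e^{-c\tau/2}+(1+\tau)^{-1/2}\big)\le\tfrac12D_*(1+\tau)^{-1/2}\qquad\text{for all }\tau\ge0.
\]
Then \eqref{boot} improves by a factor of two. By continuity it holds for all $\tau$, and so does \eqref{final}.

Since $\|d\|_\infty\le CD^{1/2}$, this proves \eqref{decay} after renaming $c$. For $t\ge C/\delta$ we have $\|d\|_\infty\le\eps$. The phase $\theta$ of Section \ref{s:delta} is then defined everywhere, and $\|P-\bar P_\delta(\theta)\|_{H^2}+\|\theta_x-1\|_{H^2}\le CD^{1/2}$.

\emph{Step 4: necessity.} Suppose that \eqref{decay} held with a fixed $C$ along a sequence as in the last assertion of the theorem. Then $D$ is bounded, and Proposition \ref{average}(i) applies on every bounded interval of $\tau$. The limiting eigenvalue measure has an atom at $z_*$ at $\tau=0$. It keeps this atom for all $\tau$, since $\dr(z_*)=0$. On the other hand, for a large fixed $\tau$ and large $n$, \eqref{decay} and \eqref{local} exclude spectrum near $z_*$. This is a contradiction.
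\end{proof}

\begin{proof}[Proof of Corollary \ref{generic}]
For $v\in\mathcal Y$, the essential spectrum of $H[\bar u_0+v]$ is $\Sigma$. If $z_*$ lies in the spectrum, it is therefore a simple isolated eigenvalue. It depends smoothly on $v$, with nonzero gradient $\phi^2/6$. This gives the hypersurface.

Let $v$ lie outside it. Since $\bar u_\delta-\bar u_0=O(\delta)$ in $L^\infty$, the spectrum of $H[\bar u_\delta+v]$ stays a fixed distance from $z_*$ for small $\delta$. By the Cauchy--Schwarz inequality, $\|d[\bar u_\delta+v]\|_{L^1}\le C\|v\|_{\mathcal Y}$. Theorem \ref{main} applies.
\end{proof}

\end{document}
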